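\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Hodd}{\mathcal{H}_{\mathrm{odd}}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ud}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title[Critical regularity for Floquet spectrum]
{The critical regularity for absolutely continuous spectrum of periodically driven systems with growing gaps}
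\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how regular a bounded time-periodic perturbation must be for Howland's theorem on the absence of
absolutely continuous Floquet spectrum to hold. If the unperturbed eigenvalues grow like $n^\kappa$ with
$\kappa>1$, the critical H\"older exponent in time is $1/\kappa$. For potentials on the circle or on an interval,
half a derivative in space or a quarter of a derivative in time suffices. Both numbers are optimal. Below them,
for almost every period, we construct arbitrarily small H\"older potentials on an interval whose monodromy
operator is purely absolutely continuous.
\end{abstract}

\maketitle

\section{Introduction}
Let $H$ be a non-negative self-adjoint operator with compact resolvent on an infinite-dimensional Hilbert space.
We list its eigenvalues with multiplicity as $\lambda_1\le\lambda_2\le\ldots$, and put
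$\calN(\lambda)=\#\{n:\lambda_n\le\lambda\}$. Fix $T>0$. A \emph{perturbation} is a $T$-periodic, strongly
measurable and uniformly bounded family $V=(V(t):t\in\RR)$ of self-adjoint operators. The equation
\[
	i u'(t)=\big(H+V(t)\big)u(t)
\]
has a unitary propagator $U_V(t,\tau)$, given by the Dyson series, and
\[
	U_V=U_V(T,0)
\]
is called the \emph{monodromy operator}. Its eigenvectors generate precompact trajectories. A solution starting
in its absolutely continuous subspace tends weakly to zero, so it eventually leaves every bounded range of
energies (see \cite{EV}).

Howland \cite{H1,H2} discovered that the second alternative is excluded when the gaps grow,
\begin{equation}\label{eq:gap}
	\lambda_{n+1}-\lambda_n\ge c n^\alpha \qquad\text{for some } \alpha>0,
\end{equation}
and $V$ is sufficiently smooth. No smallness of $V$ and no arithmetic condition on $T$ is needed. The theorem was
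extended by Nenciu \cite{N1,N2}, Joye \cite{J1} and Howland \cite{H3}, in particular to multiple eigenvalues.
All these results rest on the adiabatic approximation. They require $V$ to be differentiable, and the number of
derivatives tends to infinity as $\alpha\to0$. This leaves two questions. How much regularity is really needed?
And can the conclusion fail for a bounded potential, in a basic model such as a particle on a circle or in a box?
To our knowledge both have remained open. Our first theorem answers the former for general perturbations. Set
\[
	\omega_V(h)=\sup_{0\le\tau\le h}\int_0^T\|V(t+\tau)-V(t)\|\ud t .
\]

\begin{maintheorem}\label{thm:A}
Let $T>0$.
\begin{enumerate}[(i)]
\item If a perturbation $V$ satisfies
\[
	\liminf_{\lambda\to\infty}\ \calN(\lambda)\,\omega_V(1/\lambda)=0,
\]
then $U_V$ has no absolutely continuous spectrum.
\item If $\lambda_n=O(n^\kappa)$ for some $\kappa>1$, then there is a perturbation $V$, H\"older continuous of
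order $1/\kappa$ in the operator norm, such that $U_V$ is unitarily equivalent to the bilateral shift.
\end{enumerate}
\end{maintheorem}

Thus for $\lambda_n\asymp n^\kappa$ the condition $\omega_V(h)=o(h^{1/\kappa})$ excludes absolutely continuous
spectrum, and $\omega_V(h)=O(h^{1/\kappa})$ does not. Under \eqref{eq:gap} every H\"older exponent above
$1/(1+\alpha)$ suffices, which is always less than one derivative. The gaps and multiplicities enter only through
$\calN$. For instance, if $V$ has bounded variation it is enough that $\limsup_n\lambda_n/n=\infty$.

The perturbation in (ii) is an abstract operator, and for potentials the answer is different. Let
$\TT=\RR/2\pi\ZZ$. By a \emph{potential} we mean a bounded measurable function $v:\RR\times\TT\to\RR$ which is
$T$-periodic in the first variable. The equation
\begin{equation}\label{eq:rotor}
	i\partial_t u=-\partial_x^2u+v(t,x)u,\qquad x\in\TT,
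\end{equation}
is known as the pulsed rotor. If $v$ is even in $x$, then the restriction of \eqref{eq:rotor} to odd functions
describes a particle in a box:
\begin{equation}\label{eq:box}
	i\partial_t u=-\partial_x^2u+v(t,x)u,\qquad x\in(0,\pi),\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
Every potential on $(0,\pi)$ arises in this way. For small analytic $v$ and most periods the rotor has pure point
spectrum by a theorem of Bellissard \cite{Bel}; see \cite{DS} for finitely differentiable perturbations under
\eqref{eq:gap}. For smooth $v$ of any size the spectrum is singular \cite{H1}, and Sobolev norms grow more slowly
than any power of time \cite{Bou,MR}. We write
\[
	v(t,x)=\sum_{l,k\in\ZZ}\hat v(l,k)\,e^{2\pi i lt/T}e^{ikx}.
\]

\begin{maintheorem}\label{thm:B}
Let $T>0$. If a potential $v$ satisfies
\begin{equation}\label{eq:B}
	\sum_{l,k\in\ZZ}\min\big\{|l|^{1/2},|k|\big\}\,|\hat v(l,k)|^2<\infty,
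\end{equation}
then the monodromy operator of \eqref{eq:rotor} has no absolutely continuous spectrum. For even $v$ the same
holds for \eqref{eq:box}.
\end{maintheorem}

Condition \eqref{eq:B} holds if $v\in L^2_tH^{1/2}_x$, with no regularity in time. It also holds if
$v\in H^{1/4}_tL^2_x$, with no regularity in space. For $0<s<1$, let $\calC^s$ be the space of potentials with
finite norm
\[
	\|v\|_{\calC^s}=\sup|v|+\sup_{(t,x)\ne(t',x')}\frac{|v(t,x)-v(t',x')|}{|t-t'|^{s/2}+|x-x'|^{s}} .
\]
Theorem \ref{thm:B} covers $\calC^s$ for every $s>1/2$.

In the opposite direction, absolutely continuous spectrum is known for the $\delta$-kicked rotor when $T/\pi$ is
rational \cite{IS}, and singular continuous spectrum for rank one kicks \cite{Bourget}. These examples do not
carry over to bounded potentials. Indeed, for rational $T/\pi$ every bounded potential gives pure point spectrum
(see Section \ref{sec:other}). Our main result answers the second question, and shows that both exponents in
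\eqref{eq:B} are optimal.

\begin{maintheorem}\label{thm:C}
For almost every $T>0$ the following holds. For all $s\in(0,1/2)$ and $\epsilon>0$ there is an even potential
$v$ with $\|v\|_{\calC^s}<\epsilon$ such that the monodromy operator of \eqref{eq:box} has simple, purely
absolutely continuous spectrum equal to the unit circle. In particular, the absolutely continuous spectrum of the
monodromy operator of \eqref{eq:rotor} is the unit circle.
\end{maintheorem}

For such a potential \emph{every} solution of \eqref{eq:box} tends weakly to zero. Hence all Sobolev norms of
positive order of every non-zero solution tend to infinity. We do not decide the borderline class $\calC^{1/2}$,
and we make no claim about the even solutions of \eqref{eq:rotor}.

Theorem \ref{thm:C} follows from Theorem \ref{thm:main} and Proposition \ref{prop:gaps}. The construction
reverses the Weyl--von Neumann theorem (see \cite[Chapter X]{Kato}). We first write the free monodromy operator
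as a small Hilbert--Schmidt perturbation of an absolutely continuous unitary operator. We then realize the latter
approximately by a sequence of resonant pulses, one for each dyadic range of levels. Finally, we remove the total
error by an exact controllability theorem for the whole propagator.

Section \ref{sec:sing} contains the proofs of Theorem \ref{thm:A}(i) and Theorem \ref{thm:B}. The model operators
are built in Section \ref{sec:diag}, where Theorem \ref{thm:A}(ii) is also proved. A single pulse is analyzed in
Section \ref{sec:res}. In Section \ref{sec:exact} we prove controllability and assemble the potential. The
dependence on the period is treated in Section \ref{sec:app}.

\subsection{Notation}
We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. Integrals
and derivatives of operator functions are taken in the strong sense. The letter $c$ stands for positive constants,
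which may depend on $T$ and on the fixed exponents.

The circle carries its normalized measure. We put $e_p(x)=e^{ipx}$ and $D=-i\partial_x$. Whenever potentials are
considered, $H=D^2$. The subspace $\Hodd$ of odd functions has the orthonormal basis
$\varphi_n=(e_n-e_{-n})/\sqrt2$, $n\ge1$. Matrix entries in the two bases are denoted by
\[
	B_{p,q}=\langle Be_q,e_p\rangle,\qquad [B]_{n,m}=\langle B\varphi_m,\varphi_n\rangle .
\]
For a bounded function $f(t,x)$ with spatial Fourier coefficients $f_k(t)$, we set
$\tilde f(t)=e^{itH}f(t,\cdot)e^{-itH}$, so that
\begin{equation}\label{eq:entries}
	\tilde f(t)_{m+k,m}=f_k(t)\,e^{ik(2m+k)t}.
\end{equation}
If $(\nu_m)$ are distinct integers, then Parseval's identity on intervals of length $2\pi$ gives
\begin{equation}\label{eq:bessel}
	\Big\|\sum_m a_me^{i\nu_mt}\Big\|_{L^2(0,T)}\le c\|a\|_{\ell^2},
	\qquad
	\sum_m\Big|\int_0^Tf(t)e^{i\nu_mt}\ud t\Big|^2\le c\|f\|_{L^2(0,T)}^2 .
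\end{equation}
This applies to $\nu_m=k(2m+k)$ for each $k\neq0$.

\section{Almost conserved quantities}\label{sec:sing}
Both positive results come from finite rank observables which are almost conserved over one period. The following
lemma is one half of Voiculescu's characterization of singular spectrum \cite{Voi}. The related idea of comparing
upper bounds on the energy with Guarneri's lower bound on spreading \cite{Gua} appears in \cite{N2,J2,BJ}.

\begin{lemma}\label{lem:crit}
Let $U$ be unitary, and let $\Phi_j$ be finite rank self-adjoint operators converging strongly to $\Id$. If
$\|U^*\Phi_jU-\Phi_j\|_1\to0$, then $U$ has no absolutely continuous spectrum.
\end{lemma}
\begin{proof}
Otherwise there is $\psi\ne0$ whose spectral measure is dominated by $\mathrm{d}\theta/2\pi$. By Parseval's
identity, $\sum_l|\langle U^l\psi,g\rangle|^2\le\|g\|^2$ for all $g$. Hence $U^l\psi\to0$ weakly, and
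$\sum_l|\langle BU^l\psi,U^l\psi\rangle|\le\|B\|_1$ for every finite rank self-adjoint $B$. Therefore
\[
	|\langle\Phi_j\psi,\psi\rangle|
	=\Big|\sum_{l\ge0}\big\langle(\Phi_j-U^*\Phi_jU)U^l\psi,U^l\psi\big\rangle\Big|
	\le\|U^*\Phi_jU-\Phi_j\|_1 .
\]
Letting $j\to\infty$ we get $\psi=0$, a contradiction.
\end{proof}

\subsection{General perturbations}
Duhamel's formula gives, for any two perturbations and $\tau\le t$,
\begin{equation}\label{eq:duh}
	\|U_V(t,\tau)-U_W(t,\tau)\|\le\int_\tau^t\|V(t')-W(t')\|\ud t' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}(i)]
For $h>0$ let $W(t)=h^{-1}\int_0^hV(t+\tau)\ud\tau$. Then $\|U_V-U_W\|\le\omega_V(h)$ by \eqref{eq:duh}, and
\begin{equation}\label{eq:lipW}
	h\|W(t)-W(\tau)\|\le\int_\tau^t\|V(t'+h)-V(t')\|\ud t' .
\end{equation}
Fix a real $\phi\in C_c^\infty(-\frac12,\frac12)$ with $\phi(0)=1$, and define
\[
	\Phi(t)=\phi\big(h(H+W(t))\big).
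\]
By Fourier inversion, $\|\phi(X)-\phi(Y)\|\le c\|X-Y\|$ for self-adjoint $X,Y$ with bounded difference. In
particular $\|\Phi(0)-\phi(hH)\|=O(h)$, so $\Phi(0)\to\Id$ strongly as $h\to0$. By the min-max principle, the rank
of $\Phi(0)$ is at most $\calN(1/h)$ for small $h$.

Divide $[0,T]$ by points $t_l$ into intervals of length $\delta$. Since $W$ is Lipschitz, \eqref{eq:duh} shows
that $U_W(t_{l+1},t_l)$ differs by $O(\delta^2/h)$ from $e^{-i\delta(H+W(t_l))}$. The latter operator commutes with
$\Phi(t_l)$. Thus
\[
	\big\|U_W(t_{l+1},t_l)^*\Phi(t_{l+1})U_W(t_{l+1},t_l)-\Phi(t_l)\big\|
	\le ch\|W(t_{l+1})-W(t_l)\|+O(\delta^2/h).
\]
We sum over $l$, use \eqref{eq:lipW} and $\Phi(T)=\Phi(0)$, and let $\delta\to0$. This gives
$\|U_W^*\Phi(0)U_W-\Phi(0)\|\le c\,\omega_V(h)$, and therefore the same bound with $U_V$ in place of $U_W$. In view
of the bound on the rank,
\[
	\|U_V^*\Phi(0)U_V-\Phi(0)\|_1\le c\,\calN(1/h)\,\omega_V(h).
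\]
It remains to apply Lemma \ref{lem:crit} along a suitable sequence $h\to0$.
\end{proof}

\subsection{Potentials}
For a potential we can estimate the Hilbert--Schmidt norm instead of the operator norm. Passing to the trace norm
then costs only the square root of the rank.

\begin{proof}[Proof of Theorem \ref{thm:B}]
In this proof the constants may depend on $\|v\|_{L^\infty}$. For an integer $N\ge1$, let $\Phi e_m=\phi_me_m$ where
$\phi_m=\max\{1-m^2/N^2,0\}$. The operator $X_N=U_v^*\Phi U_v-\Phi$ has rank at most $4N$. By Lemma \ref{lem:crit},
it suffices to show that $N\|X_N\|_2^2\to0$.

Let $\gamma$ be an operator with $\|\gamma\|_2=1$. Put $\gamma(t)=U_v(t,0)\gamma U_v(t,0)^*$ and
$\delta(t)=v(t)\gamma(t)-\gamma(t)v(t)$. Then $\|\delta(t)\|_2\le c$ and
\begin{equation}\label{eq:vN}
	i\gamma_{m+k,m}'=k(2m+k)\gamma_{m+k,m}+\delta_{m+k,m}.
\end{equation}
Define $d_k\ge0$ by
\[
	d_k^2=\sum_m|\gamma_{m+k,m}(0)|^2+\int_0^T\sum_m|\delta_{m+k,m}(t)|^2\ud t .
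\]
We have $\sum_kd_k^2\le c$. Solving \eqref{eq:vN} by variation of constants, we get
$\sum_m|\gamma_{m+k,m}(t)|^2\le cd_k^2$ on $[0,T]$. The same formula, together with \eqref{eq:bessel} and
Minkowski's inequality, gives
\begin{equation}\label{eq:str}
	\Big\|\sum_mz_m\gamma_{m+k,m}\Big\|_{L^2(0,T)}\le c\,d_k\sup_m|z_m|,\qquad k\ne0,
\end{equation}
for finitely supported $(z_m)$. For $v=0$ this is a Strichartz estimate for the density with its mean removed, of
the kind studied in \cite{HR}. By \eqref{eq:vN} with $k=0$,
\begin{equation}\label{eq:trace}
	\tr(X_N\gamma)=-i\int_0^T\tr\big(\Phi\delta(t)\big)\ud t
	=-i\sum_{k\ne0}\int_0^Tv_{-k}F_k\ud t,
	\qquad F_k=\sum_m(\phi_m-\phi_{m+k})\gamma_{m+k,m}.
\end{equation}

We estimate $F_k$ in two ways. Since $|\phi_m-\phi_{m+k}|\le\min\{1,2|k|/N\}$, \eqref{eq:str} yields
\begin{equation}\label{eq:F1}
	\|F_k\|_{L^2}\le c\,d_k\min\{1,|k|/N\}.
\end{equation}
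We can also write $\phi_m-\phi_{m+k}=k(2m+k)z_m$, where $|z_m|\le N^{-2}$ and at most $4N$ of the $z_m$ are non-zero.
By \eqref{eq:vN},
\[
	F_k=iG_k'-E_k,\qquad G_k=\sum_mz_m\gamma_{m+k,m},\qquad E_k=\sum_mz_m\delta_{m+k,m}.
\]
From \eqref{eq:str} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{eq:F2}
	\|G_k\|_{L^2}\le cN^{-2}d_k,\qquad \|G_k\|_{L^\infty}+\|E_k\|_{L^2}\le cN^{-3/2}d_k .
\end{equation}

Split $v_{-k}=a_k+b_k$, where $b_k$ collects the time frequencies $|l|\le N\min\{N,|k|\}$. We use \eqref{eq:F1} for
$a_k$. For $b_k$ we integrate by parts and use \eqref{eq:F2}. The result is
\[
	\Big|\int_0^Tv_{-k}F_k\ud t\Big|
	\le c\,d_k\Big(\min\{1,|k|/N\}\|a_k\|_{L^2}+N^{-2}\|b_k'\|_{L^2}+N^{-3/2}\|b_k\|_{L^\infty}\Big).
\]
Insert this into \eqref{eq:trace} and take the supremum over $\gamma$. Then
\[
	N\|X_N\|_2^2\le c\sum_{l,k}N\min\Big\{1,\frac{|k|}{N},\frac{|l|}{N^2}\Big\}^2|\hat v(l,k)|^2
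	+\frac{c}{N^{2}}\sum_k\|b_k\|_{L^\infty}^2 .
\]
With $y=\min\{|l|^{1/2},|k|\}$, the weight in the first sum is at most $\min\{N,y^2/N\}\le y$. Hence that sum tends
to zero by \eqref{eq:B} and dominated convergence. For the second term, the Cauchy--Schwarz inequality on the
ranges $|l|\le N$ and $N<|l|\le N^2$ gives
\[
	\sum_k\|b_k\|_{L^\infty}^2\le cN+cN^2\sum_{|l|>N}\sum_k|\hat v(l,k)|^2=o(N^2).
\]
This proves the assertion for \eqref{eq:rotor}. For \eqref{eq:box} we restrict to $\Hodd$.
\end{proof}

\section{Approximate diagonalization}\label{sec:diag}
In this section $(\varphi_n:n\ge1)$ may be any orthonormal basis. Let $P_j$ be the projection onto the span of its
first $2^j$ vectors. For a bounded self-adjoint $A$ with diagonal part $\Theta$, we set
\begin{equation}\label{eq:Aj}
	A_j=P_jAP_j+(\Id-P_j)\Theta,\qquad B_j=A_j-A_{j-1}.
\end{equation}
The map $A\mapsto A_j$ is linear and does not increase the norm. The matrix of $B_j$ is supported in
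\[
	\Sigma_j=\big\{(n,m): n\ne m,\ 2^{j-1}<\max\{n,m\}\le2^j\big\},
\]
where it agrees with the matrix of $A$. We shall also use the following identity. If $X,Y$ are bounded and
self-adjoint and $\beta$ is a real $C^1$ function, then $G=e^{i\beta X}e^{-i\beta Y}$ satisfies
\begin{equation}\label{eq:interp}
	iG'=\beta'\,e^{i\beta X}(Y-X)e^{-i\beta X}\,G .
\end{equation}

\subsection{The Haar basis}
\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
Identify an eigenbasis $(\varphi_n)$ of $H$ with the Haar basis of $L^2(0,2\pi)$, in its usual order. Let $A$ be
multiplication by the variable $\theta$. Multiplication by the midpoint of the dyadic interval of length
$2\pi2^{-j}$ containing $\theta$ is within $\pi2^{-j}$ of $A$, and it is fixed by the map $A\mapsto A_j$. Hence
$\|A-A_j\|\le2\pi2^{-j}$. Consequently $A-\Theta=\sum_{j\ge1}B_j$ with $\|B_j\|\le c2^{-j}$.

Choose a diagonal operator $V_0$, with entries in $[0,2\pi/T)$, such that $H_0=H+V_0$ satisfies
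$e^{-iTH_0}=e^{-i\Theta}$. Let $\beta$ be smooth, equal to $0$ near $t=0$ and to $1$ near $t=T$. On $[0,T]$ put
\[
	V=V_0+\sum_{j\ge1}V_j,\qquad
	V_j(t)=\beta'(t)\,e^{-itH_0}e^{i\beta(t)\Theta}B_je^{-i\beta(t)\Theta}e^{itH_0},
\]
and extend $V$ periodically. By \eqref{eq:interp}, $U_V(t,0)=e^{-itH_0}e^{i\beta(t)\Theta}e^{-i\beta(t)A}$ on
$[0,T]$. Thus $U_V=e^{-iA}$, which is equivalent to the bilateral shift.

Since $B_j=P_jB_jP_j$ and $\|H_0P_j\|=O(2^{\kappa j})$, we have $\|V_j\|=O(2^{-j})$ and
$\|V_j'\|=O(2^{(\kappa-1)j})$. As $\kappa>1$, for $0<h<1$ we get
\[
	\|V(t+h)-V(t)\|=O\Big(\sum_{j\ge1}2^{-j}\min\{1,2^{\kappa j}h\}\Big)=O(h^{1/\kappa}). \qedhere
\]
\end{proof}

\subsection{A basis adapted to the free evolution}
A potential cannot imitate $V_0$, so the basis must be chosen to fit the free eigenvalues. Assume that $T/\pi$ is
irrational, and define the distinct points $\theta_n\in(0,2\pi)$ by $\theta_n\equiv Tn^2\bmod2\pi$. Let
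\[
	\Gamma_N=\sum_J|J|^2,
\]
where $J$ runs over the components of $(0,2\pi)\setminus\{\theta_1,\ldots,\theta_N\}$. The sequence $(\Gamma_N)$
decreases and $\Gamma_N\ge4\pi^2/(N+1)$. By Weyl's equidistribution theorem, $\Gamma_N\to0$.

\begin{proposition}\label{prop:model}
For every $j_0\ge1$ there is a self-adjoint operator $A$, with $0\le A\le2\pi$, such that
\begin{enumerate}[(a)]
\item $e^{-iA}$ has simple, purely absolutely continuous spectrum equal to the unit circle;
\item $[A]_{n,n}=\theta_n$ for all $n$, and $A_{j_0}=\Theta$;
\item $\|A-A_j\|_2^2\le\Gamma_{2^j}$ for all $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Starting with $\calP_0=\emptyset$, we construct families $\calP_n$ of $n$ disjoint open subintervals of
$(0,2\pi)$, none of which has an endpoint $\theta_m$ with $m>n$. There are two cases.
\begin{itemize}
\item If $\theta_n$ lies in an interval of $\calP_{n-1}$, we split that interval at $\theta_n$.
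\item Otherwise $\theta_n$ is at a positive distance from all intervals of $\calP_{n-1}$. We then add a \emph{new}
interval centered at $\theta_n$ and disjoint from them. We choose it to have length at most $2^{-n}$, to have
endpoints outside $\{\theta_m:m\ge1\}$, and to contain no $\theta_m$ with $m\ne n$ and $m\le\max\{n,2^{j_0}\}$.
\end{itemize}
An interval of $\calP_N$ contains at most one of the points $\theta_1,\ldots,\theta_N$. It therefore meets at most
two of the components $J$, and
\begin{equation}\label{eq:cells}
	\sum_{I\in\calP_N}|I|^2\le2\sum_J\sum_{I\in\calP_N}|I\cap J|^2\le2\Gamma_N .
\end{equation}

Let $O$ be the union of all new intervals. It is open and contains every $\theta_n$, so it is dense in $(0,2\pi)$.
Let $A$ be multiplication by $\theta$ on $L^2(O)$. Then (a) holds. The indicators of the intervals of $\calP_n$ span
an $n$-dimensional space $E_n$. These spaces increase, and by \eqref{eq:cells} their union is dense in $L^2(O)$. We
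identify $\varphi_n$ with a unit vector in $E_n\ominus E_{n-1}$.

The compression of $A$ to $E_n$ is diagonalized by the indicators, and its eigenvalues are the midpoints of the
intervals. Suppose that step $n$ splits $(\theta_n-a,\theta_n+b)$. In the compression of $A-\theta_n$, the eigenvalue
$(b-a)/2$ is then replaced by the pair $-a/2$, $b/2$. Comparing the traces and the Hilbert--Schmidt norms of the
compressions to $E_{n-1}$ and $E_n$, we find
\[
	[A]_{n,n}=\theta_n,\qquad 2\sum_{m<n}|[A]_{n,m}|^2=\frac{ab}2=\frac{(a+b)^2-a^2-b^2}{4}.
\]
If step $n$ adds a new interval, then $[A]_{n,n}=\theta_n$ and $[A]_{n,m}=0$ for $m<n$. The first $2^{j_0}$ steps are
of this kind, which proves (b). Finally, we sum over $n>N$ and telescope. By \eqref{eq:cells},
\[
	2\sum_{n>N}\sum_{m<n}|[A]_{n,m}|^2\le\frac14\Big(2\Gamma_N+\sum_{n>N}4^{-n}\Big)\le\Gamma_N .
\]
For $N=2^j$ this is (c).
\end{proof}

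\section{Resonant approximation}\label{sec:res}
From now on $s\in(0,1/2)$ is fixed. We work in the interaction picture, with
\[
	\tilde U_v(t,\tau)=e^{itH}U_v(t,\tau)e^{-i\tau H},\qquad \tilde U_v=\tilde U_v(T,0)=e^{iTH}U_v .
\]
This is the propagator generated by $\tilde v(t)$. In this section we prove a form of the rotating wave
approximation (compare \cite{Cha}) in which the error is controlled on all levels at once.

A \emph{drive} is a Hermitian matrix function $K(t)=(K_{n,m}(t))_{n,m\ge1}$ with entries in $C^2_c(0,T)$, such that
the numbers
\[
	\eta_{n,m}=\int_0^T|K_{n,m}''(t)|\ud t
\]
are summable. Note that $|K_{n,m}'|\le\eta_{n,m}$ and $|K_{n,m}|\le T\eta_{n,m}$. We regard $K(t)$ as an operator on
$\Hodd$, written in the basis $(\varphi_n)$. The \emph{potential of the drive} is
\begin{equation}\label{eq:pot}
	v(t,x)=-2\sum_{n,m\ge1}K_{n,m}(t)\,e^{-i(n^2-m^2)t}\cos\big((n+m)x\big),\qquad t\in[0,T],
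\end{equation}
extended periodically. It is real, continuous and even in $x$, and it has mean zero in $x$. Let $w$ be its
primitive in $x$ with mean zero. We measure drives by the two quantities
\begin{align*}
	p(K)&=\Big(\sum_{n,m}(n+m)^{2s}\log^2(n+m)\,\eta_{n,m}^2\Big)^{1/2},\\
	q(K)&=\|v\|_{L^\infty}^2+\|w\|_{L^\infty}\big(\|\partial_xv\|_{L^2}+\|\partial_tw\|_{L^2}\big),
\end{align*}
where the norms are taken over $(0,T)\times\TT$.

Define a self-adjoint operator $M(t)$ on $L^2(\TT)$ by
\[
	M_{n,-m}=M_{-n,m}=-K_{n,m},\qquad n,m\ge1,
\]
all other entries being zero. Then $\|M(t)\|=\|K(t)\|$, and $M(t)$ acts on $\Hodd$ as $K(t)$. Moreover,
$M_{r+k,r}=0$ unless $|r|<|k|$ and $|k|\ge2$, and
\begin{equation}\label{eq:vk}
	v_k(t)=\sum_rM_{r+k,r}(t)\,e^{-ik(2r+k)t}.
\end{equation}
In view of \eqref{eq:entries}, $M$ is the non-oscillating part of $\tilde v$.

For $L\ge1$, let $Q_L$ be the projection onto the span of $\{e_m:|m|>L\}$, and let
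\[
	\Lambda_L=\max\{L,|D|\}^{1+s}.
\]
The entries of the primitive of $\tilde v-M$ decay only like $1/|m|$, which is too slow for this weight. We
therefore separate the leading term and put
\[
	S(t)=\tfrac12\tilde w(t)D^{-1}Q_L,\qquad
	R(t)=\int_0^t(\tilde v-M)\ud\tau-S(t),\qquad
	Y(t)=\int_0^t\tilde vS\ud\tau .
\]
Observe that $S(T)=0$.

\begin{lemma}\label{lem:R}
If $K_{n,m}=0$ whenever $n+m<L/2$, then $\|R(t)\Lambda_L\|_2\le c\,p(K)$ for all $t\in[0,T]$.
\end{lemma}
\begin{proof}
Let $Z=R+S$. By \eqref{eq:entries} and \eqref{eq:vk},
\[
	Z_{m+k,m}(t)=\sum_{r\ne m}\int_0^tM_{r+k,r}(\tau)e^{2ik(m-r)\tau}\ud\tau,\qquad
	S_{m+k,m}(t)=\sum_r\frac{M_{r+k,r}(t)e^{2ik(m-r)t}}{2ikm}.
\]
The second formula holds for $|m|>L$, and the remaining entries of $S$ vanish. Only $|k|\ge\max\{2,L/2\}$
contribute. Fix such a $k$, and let
\[
	a_r=\int_0^T|M_{r+k,r}''|\ud t,\qquad \mu_k^2=\sum_ra_r^2=\sum_{n+n'=|k|}\eta_{n,n'}^2 .
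\]
Then $\sum_ra_r\le|k|^{1/2}\mu_k$. Two integrations by parts give
\begin{equation}\label{eq:Z}
	Z_{m+k,m}(t)=\sum_{r\ne m}\bigg(\frac{M_{r+k,r}(t)e^{2ik(m-r)t}}{2ik(m-r)}
	+O\Big(\frac{a_r}{k^2(m-r)^2}\Big)\bigg).
\end{equation}

First consider $|m|\le2|k|$. The weight $\max\{L,|m|\}^{1+s}$ is then at most $(2|k|)^{1+s}$, and $|m-r|\le3|k|$.
By \eqref{eq:Z} and Young's convolution inequality,
\[
	\sum_{|m|\le2|k|}|(Z\Lambda_L)_{m+k,m}|^2
	\le c|k|^{2s}\sum_{|m|\le2|k|}\Big(\sum_{r\ne m}\frac{a_r}{|m-r|}\Big)^2
	\le c|k|^{2s}(\log|k|)^2\mu_k^2 .
\]
Also $|(S\Lambda_L)_{m+k,m}|\le c|m|^s|k|^{-1/2}\mu_k$, so these entries contribute at most $c|k|^{2s}\mu_k^2$.

Now consider $|m|>2|k|$. Then $|m|>L$ and $|m-r|\ge|m|/2$, hence
\[
	\Big|\frac1{k(m-r)}-\frac1{km}\Big|\le\frac2{m^2}.
\]
Thus \eqref{eq:Z} gives $|R_{m+k,m}|\le cm^{-2}|k|^{1/2}\mu_k$. Since $s<1/2$,
\[
	\sum_{|m|>2|k|}|(R\Lambda_L)_{m+k,m}|^2\le c|k|\mu_k^2\sum_{|m|>2|k|}|m|^{2s-2}\le c|k|^{2s}\mu_k^2 .
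\]
Summation over $k$ finishes the proof.
\end{proof}

The term $S$ is harmless in the next iteration, because the product $vw$ is again a derivative in $x$.

\begin{lemma}\label{lem:Y}
For all $t\in[0,T]$ we have $\|Y(t)\Lambda_L\|_2\le c\,q(K)$.
\end{lemma}
\begin{proof}
Let $f=w^2/2$ and $g=vw=\partial_xf$. Then $\tilde vS=\frac12\tilde gD^{-1}Q_L$, so
\[
	|(Y(t)\Lambda_L)_{m+k,m}|\le|m|^s\Big|\int_0^tg_k(\tau)e^{ik(2m+k)\tau}\ud\tau\Big|.
\]
We have $g_0=0$. Let $k\ne0$. By \eqref{eq:bessel}, the squares of the entries with $|m|\le|k|$ sum to at most
$c|k|^{2s}\|g_k\|_{L^2}^2$. For $|m|>|k|$ we have $|2m+k|\ge|m|$. Using $g_k=ikf_k$ and $f_k(0)=0$, an integration
by parts bounds the entry by
\[
	|m|^{s-1}\Big(|f_k(t)|+\Big|\int_0^tf_k'(\tau)e^{ik(2m+k)\tau}\ud\tau\Big|\Big).
\]
By $s<1/2$ and \eqref{eq:bessel}, the squares of these numbers sum to at most $c(|f_k(t)|^2+\|f_k'\|_{L^2}^2)$.
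Altogether,
\[
	\|Y(t)\Lambda_L\|_2\le c\big(\|\partial_xg\|_{L^2}+\|f\|_{L^\infty}+\|\partial_tf\|_{L^2}\big).
\]
It remains to note that $\partial_xg=v^2+w\partial_xv$, $\partial_tf=w\partial_tw$ and
$\|w\|_{L^\infty}\le2\pi\|v\|_{L^\infty}$.
\end{proof}

\begin{proposition}\label{prop:pulse}
Let $N\ge1$ and let $K$ be a drive with $K_{n,m}=0$ unless $N/2<\max\{n,m\}\le N$. Assume that $\|K(t)\|\le1$ and
$\|v\|_{L^\infty}\le1$. If $iG'=KG$ and $G(0)=\Id$, then on $\Hodd$
\[
	\big\|\big(\tilde U_v-G(T)\big)\Lambda_N\big\|_2\le c\big(p(K)+q(K)\big).
\]
\end{proposition}
\begin{proof}
Extend $G$ to $L^2(\TT)$ as the solution of $iG'=MG$, $G(0)=\Id$. Take $L=N$ and write $Z=R+S$. Duhamel's formula
and an integration by parts give
\[
	\tilde U_v-G(T)=-i\int_0^T\tilde U_v(T,t)Z'G\ud t
	=-iZ(T)G(T)-\int_0^T\tilde U_v(T,t)(\tilde vZ-ZM)G\ud t .
\]
Since $Q_NM=0$, we have $SM=0$ and $SG=S$. The only term involving $S$ is therefore
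\[
	\int_0^T\tilde U_v(T,t)\tilde vS\ud t=Y(T)-i\int_0^T\tilde U_v(T,t)\tilde vY\ud t .
\]
Hence
\[
	\tilde U_v-G(T)=-iR(T)G(T)-Y(T)-\int_0^T\tilde U_v(T,t)\big(\tilde vRG-RMG-i\tilde vY\big)\ud t .
\]
Both $M$ and $G$ commute with $\Lambda_N$. We multiply by $\Lambda_N$ on the right and apply Lemmas \ref{lem:R}
and \ref{lem:Y}.
\end{proof}

\section{The exact monodromy operator}\label{sec:exact}
In this section potentials are even and all operators are restricted to $\Hodd$. Let $\calI$ be the Banach space of
operators with finite norm
\[
	\|B\|_\calI=\|B\Lambda_1\|_2=\Big(\sum_{n,m}m^{2+2s}|[B]_{n,m}|^2\Big)^{1/2}.
\]
We have $\|B\|\le\|B\|_\calI$ and $\|XB\|_\calI\le\|X\|\|B\|_\calI$. H\"older norms will be estimated by the
elementary implication
\begin{equation}\label{eq:holder}
	\|f^{(j)}\|_{L^\infty}+2^{-j}\|\partial_xf^{(j)}\|_{L^\infty}+4^{-j}\|\partial_tf^{(j)}\|_{L^\infty}\le a2^{-js}
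	\ \text{ for all } j\ge1
	\quad\Longrightarrow\quad
	\Big\|\sum_jf^{(j)}\Big\|_{\calC^s}\le ca .
\end{equation}

\subsection{Local controllability of the propagator}
The proof of the next theorem follows a scheme familiar from bilinear control: solve a moment problem, establish
a hidden regularity of the end-point map, and invert that map. Beauchard and Laurent \cite{BL} used it for one
state, and Morancey and Nersesyan \cite{MN} for finitely many. Our control depends on both $t$ and $x$, which allows
us to steer all states simultaneously.

\begin{theorem}\label{thm:control}
For every $T>0$ there are $\delta>0$ and $c>0$ with the following property. If $X$ is a unitary operator on $\Hodd$
with $\|X-\Id\|_\calI<\delta$, then $X=\tilde U_v$ for an even potential $v$ which vanishes for $t\in[0,T/2]$ and
satisfies $\|v\|_{\calC^s}\le c\|X-\Id\|_\calI$.
\end{theorem}
\begin{proof}
Fix a real $\xi\in C_c^\infty(T/2,T)$ with integral one. Choose $k_0$ so large that for $k\ge k_0$ the convolution
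$\xi_k=\xi*\frac k\pi\mathbf 1_{[0,\pi/k]}$ is supported in $(T/2,T)$. Then
\begin{equation}\label{eq:moment}
	\int_0^T\xi_k(t)e^{2iklt}\ud t=\begin{cases}1&\text{if } l=0,\\0&\text{if } l\ne0,\end{cases}
\end{equation}
for all $l\in\ZZ$. For $2\le k<k_0$, linear independence of exponentials provides a real
$\xi_k\in C_c^\infty(T/2,T)$ satisfying \eqref{eq:moment} for $|l|<k$. The family $(\xi_k)$ is bounded in $C^2$.

Let $\calI_{\mathrm{sa}}$ be the real Banach space of self-adjoint elements of $\calI$. To $B\in\calI_{\mathrm{sa}}$
we assign
\[
	K_{n,m}(t)=\xi_{n+m}(t)[B]_{n,m}
\]
and the potential $v=v(B)$ given by \eqref{eq:pot}. The map $B\mapsto v(B)$ is linear.

\begin{claim}\label{clm:size}
$K$ is a drive, $\|v\|_{\calC^s}+p(K)\le c\|B\|_\calI$, and $q(K)\le c\|B\|_\calI^2$.
\end{claim}
Let $b_k^2=\sum_{n+m=k}|[B]_{n,m}|^2$. As $B$ is self-adjoint, $\sum_kk^{2+2s}b_k^2\le c\|B\|_\calI^2$. This bounds
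$p(K)$. By the Cauchy--Schwarz inequality it also gives
\[
	\sum_{2^j\le n+m<2^{j+1}}|[B]_{n,m}|\le c2^{-js}\|B\|_\calI .
\]
Hence $K$ is a drive, and \eqref{eq:holder} bounds $\|v\|_{\calC^s}$. For $n+m=k$, the frequencies $n^2-m^2$ are
distinct and at most $k^2$ in modulus. So \eqref{eq:bessel} yields $\|v_k\|_{L^2}+k^{-2}\|v_k'\|_{L^2}\le cb_k$.
Therefore $\|\partial_xv\|_{L^2}^2+\|\partial_tw\|_{L^2}^2\le c\sum_kk^2b_k^2$, and the claim is proved.

Next, let $\Omega_0=\Id$ and $\Omega_{j+1}(t)=\int_0^t\tilde v\,\Omega_j\ud\tau$, so that
$\tilde U_v=\sum_{j\ge0}(-i)^j\Omega_j(T)$.

\begin{claim}\label{clm:analytic}
The map $B\mapsto\tilde U_{v(B)}-\Id$ is real analytic from a neighborhood of $0$ in $\calI_{\mathrm{sa}}$ to $\calI$.
\end{claim}
We use the operators of Section \ref{sec:res} with $L=1$. They all preserve $\Hodd$, and
\[
	\Omega_1(t)-S(t)=R(t)+\int_0^tK\ud\tau,\qquad
	\Omega_2(t)=Y(t)+\int_0^t\tilde v\,(\Omega_1-S)\ud\tau .
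\]
Recall that $S(T)=0$, and note that $\|K(t)\|_\calI\le c\|B\|_\calI$. Lemmas \ref{lem:R} and \ref{lem:Y} and Claim
\ref{clm:size} give $\|\Omega_1(T)\|_\calI\le c\|B\|_\calI$ and $\sup_t\|\Omega_2(t)\|_\calI\le c\|B\|_\calI^2$. Each
further iteration costs a factor $T\|v\|_{L^\infty}$. Hence
\[
	\|\Omega_j(T)\|_\calI\le(c\|B\|_\calI)^j,\qquad j\ge1 .
\]
Now $\Omega_j(T)$ is a homogeneous polynomial of degree $j$ in $B$. By polarization, its symmetric $j$-linear form
takes values in $\calI$ and has norm at most $(ec)^j$. This proves the claim.

\begin{claim}\label{clm:linear}
The linear map $B\mapsto\Omega_1(T)$ is an automorphism of $\calI_{\mathrm{sa}}$.
\end{claim}
We have just seen that it is bounded. Since $v$ is even,
\[
	[\Omega_1(T)]_{n,m}=-\int_0^Tv_{n+m}\,e^{i(n^2-m^2)t}\ud t+\int_0^Tv_{n-m}\,e^{i(n^2-m^2)t}\ud t .
\]
By \eqref{eq:pot} and \eqref{eq:moment}, the first term equals $[B]_{n,m}$. Denote the second by $[\calL B]_{n,m}$.
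With $k=|n-m|$,
\[
	[\calL B]_{n,m}=-\sum_{n'+m'=k}[B]_{n',m'}\int_0^T\xi_k(t)\,e^{ik(\pm(n+m)-(n'-m'))t}\ud t,
\]
where $\pm$ is the sign of $n-m$, and the sum is empty for $k<2$. The numbers $n+m$ and $n'-m'$ have the parity of
$k$, and $|n'-m'|<k<n+m$. So every frequency here is a non-zero multiple of $2k$, and the entry vanishes if
$k\ge k_0$.

Suppose that $[B]_{n,m}=0$ for $n+m<r$. Then $[\calL B]_{n,m}=0$ unless $r\le|n-m|<k_0$. In particular, the entries of
$\calL B$ vanish for $n+m<r+2$, and $\calL B=0$ if $r\ge k_0$. Thus $\calL$ is nilpotent and $\Id+\calL$ is
invertible, as claimed.

To finish the proof, define for unitary $X$
\[
	F(X)=\tfrac i2(X-X^*)=\tfrac i2(\Id+X^*)(X-\Id).
\]
This operator is self-adjoint, and $\|F(X)\|_\calI\le\|X-\Id\|_\calI$. By Claim \ref{clm:analytic}, the map
$B\mapsto F(\tilde U_{v(B)})$ is continuously differentiable near $0$, with values in $\calI_{\mathrm{sa}}$. Its
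derivative at $0$ is the map in Claim \ref{clm:linear}. If $\delta$ is small, the inverse function theorem gives $B$
with
\[
	F(\tilde U_{v(B)})=F(X),\qquad\|B\|_\calI\le c\|X-\Id\|_\calI .
\]
A unitary operator $X$ with $\|X-\Id\|<1$ equals $e^{-i\arcsin F(X)}$. Hence $\tilde U_{v(B)}=X$ for small $\delta$,
and Claim \ref{clm:size} gives the bound on $v(B)$.
\end{proof}

\subsection{Construction of the potential}
\begin{theorem}\label{thm:main}
Let $T/\pi$ be irrational and $0<s<\sigma<1/2$. Suppose that $\Gamma_N=O(N^{-2\sigma})$. Then for every $\epsilon>0$
there is an even potential $v$ with $\|v\|_{\calC^s}<\epsilon$ such that the restriction of $U_v$ to $\Hodd$ has
simple, purely absolutely continuous spectrum equal to the unit circle.
\end{theorem}
\begin{proof}
Let $j_0$ be a large integer. No constant below depends on it. Take the operator $A$ on $\Hodd$ given by Proposition
\ref{prop:model}, and define $A_j$ and $B_j$ by \eqref{eq:Aj}. Then
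\[
	e^{-iTH}=e^{-i\Theta},\qquad A_{j_0}=\Theta,\qquad\|A-A_j\|\to0,\qquad\|B_j\|_2\le c2^{-j\sigma}.
\]
We shall find $v$ with $U_v=e^{-iA}$. For $j>j_0$ and $\beta\in[0,1]$, put
\[
	C_j(\beta)=e^{i\beta A_{j-1}}B_je^{-i\beta A_{j-1}}.
\]
The operator $A_{j-1}$ commutes with $P_{j-1}$ and is diagonal on the range of $\Id-P_{j-1}$. Hence the matrix of
$C_j(\beta)$ is again supported in $\Sigma_j$. In particular, its diagonal vanishes. Since $\|A_{j-1}\|\le2\pi$,
\begin{equation}\label{eq:Cj}
	\|C_j\|_2+\|C_j'\|_2+\|C_j''\|_2\le c2^{-j\sigma}.
\end{equation}
Consider the real function on $[0,1]\times\TT^2$ given by
\[
	f^{(j)}(\beta,t,x)=\sum_{n,m}[C_j(\beta)]_{n,m}\,e^{-i(n^2-m^2)t}\cos\big((n+m)x\big).
\]
We are free to conjugate $A$ by a diagonal operator with entries $\varepsilon_n=\pm1$. This preserves everything
stated so far, and it multiplies $[C_j(\beta)]_{n,m}$ by $\varepsilon_n\varepsilon_m$.

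\begin{claim}\label{clm:signs}
The signs can be chosen so that $\sup|f^{(j)}|\le cj^32^{-j\sigma}$ for all $j>j_0$.
\end{claim}
We use the method of Salem and Zygmund \cite{SZ}. Let the signs be independent and uniformly distributed. At each
point, $f^{(j)}$ is a quadratic form in the signs without diagonal terms. Its second moment is therefore at most
$2\|C_j(\beta)\|_2^2$. Bonami's inequality \cite{Bon} states that for such a form and $r\ge2$, the $L^r$ norm is at
most $r-1$ times the $L^2$ norm. With $r=j$ we get
\[
	\big(\mathbb E|f^{(j)}(\beta,t,x)|^j\big)^{1/j}\le cj2^{-j\sigma}.
\]
By \eqref{eq:Cj} and the Cauchy--Schwarz inequality, the first derivatives of $f^{(j)}$ are bounded by
$c2^{3j}2^{-j\sigma}$. So, up to an error $c2^{-j\sigma}$, the supremum can be taken over a fixed grid of $c2^{9j}$
points. Consequently
\[
	\mathbb E\sup|f^{(j)}|\le c2^{-j\sigma}+(c2^{9j})^{1/j}\,cj2^{-j\sigma}\le cj2^{-j\sigma}.
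\]
Thus $\sum_jj^{-3}2^{j\sigma}\sup|f^{(j)}|$ has expectation at most $c$, which proves the claim.

Fix such signs. Let $\beta_j$ be a smooth function increasing from $0$ to $1$, with $\beta_j'$ supported in
$(T/(j+1),T/j)$, and with $r$th derivative bounded by $cj^{2r}$ for $r\le3$. We define the drive $K^{(j)}$ and its
potential $v^{(j)}$ by
\[
	K^{(j)}(t)=\beta_j'(t)\,C_j(\beta_j(t)),\qquad v^{(j)}(t,x)=-2\beta_j'(t)\,f^{(j)}(\beta_j(t),t,x).
\]
By \eqref{eq:interp}, the propagator generated by $K^{(j)}$ over $[0,T]$ is
\[
	G_j=e^{iA_{j-1}}e^{-iA_j}.
\]

The function $f^{(j)}$ is a trigonometric polynomial of degree at most $4^j$ in $t$ and $2^{j+1}$ in $x$, and
$|\partial_\beta f^{(j)}|\le c2^j2^{-j\sigma}$. Claim \ref{clm:signs} and Bernstein's inequality give
\begin{equation}\label{eq:vj}
	\|v^{(j)}\|_{L^\infty}+2^{-j}\|\partial_xv^{(j)}\|_{L^\infty}+4^{-j}\|\partial_tv^{(j)}\|_{L^\infty}
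	\le cj^72^{-j\sigma}.
\end{equation}
Bohr's inequality \cite{Bohr} says that if a trigonometric polynomial $f$ has all its frequencies in $|k|\ge k_1>0$,
then its primitive with mean zero is bounded by $\frac{\pi}{2k_1}\sup|f|$. We apply it in $x$ to $v^{(j)}$ and
$\partial_tv^{(j)}$, with $k_1=2^{j-1}$. Together with \eqref{eq:vj}, it yields
\[
	q(K^{(j)})\le c\big(j^72^{-j\sigma}\big)^2 .
\]
By \eqref{eq:Cj}, $\|\partial_t^2K^{(j)}\|_2\le cj^62^{-j\sigma}$. Minkowski's inequality then gives
\[
	p(K^{(j)})\le cj^72^{-j(\sigma-s)}.
\]
If $j_0$ is large, Proposition \ref{prop:pulse} applies with $N=2^j$ for all $j>j_0$, and
\begin{equation}\label{eq:err}
	\big\|(\tilde U_{v^{(j)}}-G_j)\Lambda_{2^j}\big\|_2\le cj^72^{-j(\sigma-s)}.
\end{equation}

We now accumulate the errors. Set
\[
	\rho=\sum_{j>j_0}j^72^{-j(\sigma-s)},
\]
which tends to zero as $j_0\to\infty$. For $J\ge j_0$ let
\[
	\mathcal U_J=\tilde U_{v^{(j_0+1)}}\cdots\tilde U_{v^{(J)}},\qquad
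	W_J=G_{j_0+1}\cdots G_J=e^{i\Theta}e^{-iA_J},\qquad
	X_J=\mathcal U_JW_J^*,
\]
empty products being $\Id$. Then
\[
	X_J-X_{J-1}=\mathcal U_{J-1}\big(\tilde U_{v^{(J)}}-G_J\big)W_J^* .
\]
The unitary operator $W_J$ fixes $\varphi_n$ for $n>2^J$, so it commutes with $\Lambda_{2^J}$. Since
$\Lambda_1\le\Lambda_{2^J}$, \eqref{eq:err} implies
\[
	\|X_J-X_{J-1}\|_\calI\le\big\|(\tilde U_{v^{(J)}}-G_J)\Lambda_{2^J}\big\|_2\le cJ^72^{-J(\sigma-s)}.
\]
Hence $X_J$ converges in norm to a unitary operator $X$ with $\|X-\Id\|_\calI\le c\rho$. The same bound holds for
$X^*-\Id=-X^*(X-\Id)$. For large $j_0$, Theorem \ref{thm:control} provides an even potential $v^\star$, vanishing on
$[0,T/2]$, with $\tilde U_{v^\star}=X^*$ and $\|v^\star\|_{\calC^s}\le c\rho$. We define
\[
	v=v^\star+\sum_{j>j_0}v^{(j)}.
\]
By \eqref{eq:holder} and \eqref{eq:vj}, $\|v\|_{\calC^s}\le c\rho$, which is less than $\epsilon$ for large $j_0$.

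The summands are supported in disjoint time intervals. Pulses with larger $j$ act earlier, and $v^\star$ acts last.
Therefore, by \eqref{eq:duh},
\[
	\tilde U_v=X^*\lim_{J\to\infty}\mathcal U_J=X^*\lim_{J\to\infty}X_JW_J=e^{i\Theta}e^{-iA}.
\]
Thus $U_v=e^{-iTH}\tilde U_v=e^{-iA}$, and Proposition \ref{prop:model}(a) completes the proof.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{Typical periods}
Theorem \ref{thm:main} needs only a mean square bound on the gaps between the points $\theta_n$. A variance
computation supplies it with an essentially optimal exponent.

\begin{proposition}\label{prop:gaps}
For almost every $T>0$ we have $\Gamma_N=O(N^{-2\sigma})$ for all $\sigma<1/2$.
\end{proposition}
\begin{proof}
The number $\Gamma_N$ depends only on $T$ modulo $2\pi$. Let $\mathbb E$ denote the average over $T\in(0,2\pi)$. For
$0<h<2\pi$ and $\theta\in\TT$, let $Z_h(\theta)$ be the number of $n\le N$ for which $\theta_n$ lies in the arc
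$(\theta,\theta+h)$. Its mean in $\theta$ is $Nh/2\pi$. If $(a_l)$ are the Fourier coefficients of the indicator of
$(0,h)$, then
\[
	\mathbb E\int_0^{2\pi}\Big|Z_h(\theta)-\frac{Nh}{2\pi}\Big|^2\frac{\mathrm d\theta}{2\pi}
	=\sum_{l\ne0}|a_l|^2\,\mathbb E\Big|\sum_{n\le N}e^{ilTn^2}\Big|^2\le\frac{Nh}{2\pi}.
\]
The function $Z_h$ vanishes on a set of Lebesgue measure at least $z(h)=\sum_J\max\{|J|-h,0\}$. By Chebyshev's
inequality, $\mathbb E\,z(h)\le\min\{2\pi,4\pi^2/(Nh)\}$. Hence
\[
	\mathbb E\,\Gamma_N=2\int_0^{2\pi}\mathbb E\,z(h)\ud h\le\frac{c\log(2N)}N .
\]
It follows that $\sum_jj^{-3}2^j\Gamma_{2^j}<\infty$ for almost every $T$. Since $(\Gamma_N)$ decreases, this proves
the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $T$ be as in Proposition \ref{prop:gaps}, with $T/\pi$ irrational. Given $s<1/2$, apply Theorem \ref{thm:main}
with any $\sigma\in(s,1/2)$.
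\end{proof}

\subsection{Diophantine and rational periods}\label{sec:other}
Suppose that $T/\pi$ is irrational and not a Liouville number. By the inequalities of Weyl and of Erd\H{o}s and
Tur\'an (see \cite[Chapters 1 and 3]{Mon}), the discrepancy of $\theta_1,\ldots,\theta_N$ is $O(N^{-\delta})$ for
some $\delta>0$. Hence $\Gamma_N\le2\pi\max_J|J|=O(N^{-\delta})$. By Theorem \ref{thm:main}, the conclusion of Theorem
\ref{thm:C} holds for \emph{every} such period and all sufficiently small $s>0$.

Some restriction on the period is necessary. Let $T/\pi$ be rational and let $v$ be any potential. Subtracting
$v_0(t)$ only multiplies $U_v$ by a scalar, so we may assume that $v_0=0$. By \eqref{eq:entries} and
\eqref{eq:bessel},
\[
	\sup_{0\le t\le T}\Big\|\int_0^t\tilde v\ud\tau\Big\|_2\le c\|v\|_{L^2}.
\]
The Dyson series then shows that $U_v-e^{-iTH}$ is a Hilbert--Schmidt operator on $L^2(\TT)$. Since $e^{-iTH}$ has
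finite spectrum, the spectrum of $U_v$ is countable, and therefore pure point.

\end{document}
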